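\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Pl}{\mathcal P}
\newcommand{\Ql}{\mathcal Q}
\newcommand{\Rl}{\mathcal R}
\newcommand{\Cl}{\mathcal C}
\newcommand{\Dl}{\mathcal D}
\newcommand{\mH}{\mathcal H}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\ot}{\otimes}
\newcommand{\oot}{\mathbin{\overline\otimes}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The symmetric enveloping algebra remembers the standard invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
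Curran, Jones and Shlyakhtenko associated a II$_1$ factor $M\boxtimes M$ to any subfactor planar algebra. We prove that this factor alone, without its distinguished subfactor, determines the standard invariant up to Morita equivalence and complex conjugation. A stabilized version of the factor is a complete invariant for this relation. In particular, the Temperley-Lieb-Jones factors are pairwise non-isomorphic. We also determine when $M\boxtimes M$ embeds in $L\F_2\oot L\F_2$. This never happens at an index strictly between $4$ and $\|E_{10}\|^2=4.026\ldots$
\end{abstract}

\maketitle

\section{Introduction and main results}

The analytic theory of standard invariants is built on the symmetric enveloping inclusion $M\oot M^\op\subset M\boxtimes M$ of Popa \cite{Po99}, see also \cite{LR}. Amenability, property (T) and the Haagerup property of a standard invariant can all be expressed as relative properties of this inclusion \cite{Po99,PV}. For the subfactors of Guionnet, Jones and Shlyakhtenko \cite{GJS}, the inclusion has a description by planar diagrams \cite{CJS}. Brothier and Jones used it to turn Hilbert modules over a planar algebra into bimodules over $M\boxtimes M$ \cite{BJ}.

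In all of this work the subfactor $M\oot M^\op$ is part of the data. We ask how much is lost when it is forgotten. The factor $M$ retains very little, since it is $L\F_\infty$ for every planar algebra of infinite depth \cite{Ha}. We show that $M\boxtimes M$ behaves in the opposite way.

Throughout, a planar algebra is a subfactor planar algebra \cite{Jo99} with loop parameter $\delta>1$. We write $S(\Pl)$ for the factor $M\boxtimes M$ of $\Pl$, $\Cl_\Pl$ for the tensor category formed by its even part, and $\overline\Cl_\Pl$ for the complex conjugate category.

\begin{theo}\label{theo:rigid}
If $S(\Pl)$ and $S(\Ql)$ are stably isomorphic, then $\Cl_\Ql$ is Morita equivalent to $\Cl_\Pl$ or to $\overline\Cl_\Pl$. The same conclusion holds if $S(\Ql)$ is replaced by the symmetric enveloping algebra of any non-hyperfinite extremal subfactor with planar algebra $\Ql$.
\end{theo}

\begin{coro}\label{coro:TLJ}
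The factors $S(TLJ(\delta))$, where $\delta\in\{2\cos\frac\pi n,\ n\geqslant4\}\cup[2,\infty)$, are pairwise not stably isomorphic.
\end{coro}

The Haagerup property and property (T) of $\Cl_\Pl$ are Morita invariant \cite{NY16,NY18}. They are therefore determined by the isomorphism class of $S(\Pl)$, although $S(\Pl)$ itself always has the Haagerup property.

Coloring the strings with infinitely many colors gives a factor $S_\infty(\Pl)$, in the spirit of the universal subfactors of \cite{PS}. For these factors the classification is complete.

\begin{theo}\label{theo:complete}
The factors $S_\infty(\Pl)$ and $S_\infty(\Ql)$ are stably isomorphic if and only if $\Cl_\Ql$ is Morita equivalent to $\Cl_\Pl$ or to $\overline\Cl_\Pl$.
\end{theo}

One can think of $S(\Pl)$ as the von Neumann algebra of a fiber product $\F\times_\Gamma\F$ of two free groups, with the common quotient $\Gamma$ replaced by $\Cl_\Pl$. A fiber product of groups is contained in the direct product. For planar algebras there is an obstruction, which we identify exactly.

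\begin{theo}\label{theo:embed}
The factor $S(\Pl)$ embeds unitally in $L\F_2\oot L\F_2$ if and only if $\Pl$ embeds in the planar algebra of a connected bipartite graph with a positive square summable $\delta$-eigenvector.

In particular, $S(TLJ(\delta))$ embeds if and only if such a graph exists, and $S(\Pl)$ does not embed when $4<\delta^2<\|E_{10}\|^2$.
\end{theo}

This is the interval in which Popa conjectures that there is no irreducible hyperfinite subfactor \cite{Po23}. We do not prove that conjecture. We also leave open the hyperfinite case of Theorem \ref{theo:rigid}, and whether $S(\Pl)$ is isomorphic to $S_\infty(\Pl)$.

The closest earlier results are the unique prime factorization theorem of Ozawa and Popa \cite{OP}, and the rigidity theorems of Chifan, Das and Khan for certain fiber products of groups \cite{CDK}. We use Popa's spectral gap argument \cite{Po07}, with a deformation that rotates the colors of the strings. The category is then recovered from the finite index bimodules that occur in $L^2(S(\Pl))$.

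\section{Preliminaries}\label{sec:prelim}

All von Neumann algebras have separable predual, and $H^\infty$ is the direct sum of countably many copies of $H$. Two rigid C$^*$-tensor categories are \emph{Morita equivalent} if they are the diagonal corners of a connected rigid C$^*$-2-category with two objects \cite{Mu}.

\subsection{The symmetric enveloping algebra with colored strings}

We view $\Pl$ as a 2-category whose objects are the two shadings. Let $Z$ be the 1-morphism given by one string and put $X=Z\ot\overline Z$. Then $X$ generates $\Cl_\Pl$, and $\Pl^+_{n+m}=\Hom(X^{\ot m},X^{\ot n})$ is the space of boxes with $2n$ strings on top and $2m$ on the bottom.

Let $I$ be a non-empty countable set of colors, and put
$$D(n,m)=\Hom(X^{\ot m},X^{\ot n})\ot\C[I^{2n}\times I^{2m}].$$
We call an elementary tensor a \emph{diagram}. It is a box with a color word $w$ on top and a color word $w'$ on the bottom. To multiply two diagrams $x$ and $y$, place $x$ to the left of $y$. Join the last $a$ top strings of $x$ to the first $a$ top strings of $y$, do the same with $b$ bottom strings, and sum over all possible $a,b\geqslant0$. A term is zero unless joined strings have equal colors. The involution is the left-right reflection, and the trace is the component in $D(0,0)=\C$. Diagrams with different color words are orthogonal. For fixed color words the inner product is that of $\Pl$.

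For one color this is the algebra of \cite[Section 2]{CJS}. For $k$ colors it is the same construction applied to the planar algebra generated by $Z^{\oplus k}$, which has the same category. An inclusion of color sets gives a trace preserving inclusion of $*$-algebras. So for every $I$ the GNS completion is a II$_1$ factor $S_I(\Pl)$. We write $S(\Pl)$ when $|I|=1$ and $S_\infty(\Pl)$ when $I$ is infinite.

Let $M$ and $M^\op$ be generated by the spaces $D(n,0)$ and $D(0,m)$ respectively. They are commuting non-amenable II$_1$ factors. For $U\in\Cl_\Pl$ consider the $M$-bimodule
$$H_U=\bigoplus_{n\geqslant0}\Hom(U,X^{\ot n})\ot\ell^2(I^{2n}).$$
The assignment $U\mapsto H_U$ is a fully faithful unitary tensor functor, and the left and right dimensions of $H_U$ are both $d(U)$. This is the realization theorem of \cite{GJS}, see also \cite{BHP}. It passes to infinite $I$ because the subfactors given by finite sets of colors form non-degenerate commuting squares. Decomposing a box along a horizontal line, we get an isomorphism of $M\oot M^\op$-bimodules
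\begin{equation}\label{eq:decomp}
L^2(S_I(\Pl))=\bigoplus_{U\in\Irr\Cl_\Pl}H_U\ot\overline{H_U}.
\end{equation}
The $M^\op$-bimodules $\overline{H_U}$ form a copy of $\overline\Cl_\Pl$.

\subsection{Intertwining by bimodules}\label{sec:intertwining}

We call a bimodule over a II$_1$ factor on the right \emph{right-finite} if its right dimension is finite. Let $B\subset S$ be II$_1$ factors and let $A\subset pSp$ be a von Neumann subalgebra. Following Popa \cite{Po06}, we write $A\prec B$ if $pL^2(S)$ contains a non-zero right-finite $A$-$B$-subbimodule. We use the following facts, see \cite[Section 3]{Va}.
\begin{enumerate}
\item[(I1)] If $A\not\prec B_1$ and $A\not\prec B_2$, there are unitaries $u_j\in A$ such that $\|E_{B_i}(xu_jy)\|_2\to0$ for all $x,y\in S$ and $i=1,2$. The projection of $u_j$ on any right $B_i$-submodule of $L^2(S)$ of finite dimension then tends to $0$.
\item[(I2)] If $p=1$ and $A\prec B$, then $B'\cap S\prec A'\cap S$.
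\item[(I3)] If $A\prec B$ and $L^2(S)$ is spanned by right-finite $B$-$B_1$-subbimodules, then $A\prec B_1$.
\end{enumerate}
An element $x\in S$ \emph{quasi-normalizes} $B$ if $Bx\subset\sum_ix_iB$ and $xB\subset\sum_iBx_i$ for finitely many $x_i\in S$. We say that $B$ is \emph{quasi-regular} if these elements generate $S$.

\subsection{Symmetric pairs}

\begin{defi}
A \emph{symmetric pair} in a II$_1$ factor $S$ is a pair of commuting II$_1$ subfactors $(M_1,M_2)$ such that
$$L^2(S)\cong\bigoplus_{U\in\Irr\Cl_1}U\ot U'$$
as an $M_1\oot M_2$-bimodule. Here $\Cl_i$ is a full rigid tensor category of finite index $M_i$-bimodules, and $U\mapsto U'$ is a bijection from $\Irr\Cl_1$ to $\Irr\Cl_2$. We call $\Cl_i$ \emph{the category of} $M_i$.
\end{defi}

By (\ref{eq:decomp}), $(M,M^\op)$ is a symmetric pair in $S_I(\Pl)$. The same holds in the symmetric enveloping algebra of any extremal subfactor \cite[Theorem 4.5]{Po99}. If $p\in M_1$ is a non-zero projection, then $(pM_1p,M_2p)$ is a symmetric pair in $pSp$ with equivalent categories.

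We record some consequences of the definition. The irreducible objects of $\Cl_i$ are exactly the irreducible $M_i$-bimodules that embed in $L^2(S)$. Since only the trivial one has central vectors,
$$M_1'\cap S=M_2\quad\text{and}\quad M_2'\cap S=M_1.$$
As an $M_1$-$M_2$-bimodule, $L^2(S)$ is contained in a multiple of the coarse bimodule. Hence $M_1\not\prec M_2$, and similarly $M_2\not\prec M_1$. Finally, if $\xi\in U$ and $\eta\in U'$ are bounded vectors, then $\xi\ot\eta$ belongs to $S$ \cite[Lemma 2.5]{PSV}. Expanding $\xi$ in left and right Pimsner-Popa bases shows that $\xi\ot\eta$ quasi-normalizes $M_1$. So $M_1$ is quasi-regular, and so is $M_2$.

\begin{lemma}\label{lem:induction}
Let $(M_1,M_2)$ be a symmetric pair in $S$.
\begin{enumerate}
\item Let $N\subset S$ be a II$_1$ subfactor such that $N'\cap S$ is a factor, and let $H$ be an irreducible right-finite $N$-$M_1$-bimodule. Then $H$ embeds in $L^2(S)$ if and only if
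$$(H\ot_{M_1}L^2(S))^\infty\cong L^2(S)^\infty\quad\text{as $N$-$S$-bimodules.}$$
\item For $U\in\Irr\Cl_1$ we have $U\ot_{M_1}L^2(S)\cong\overline{U'}\ot_{M_2}L^2(S)$ as $(M_1\oot M_2)$-$S$-bimodules.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $H=q(\C^n\ot L^2(M_1))$, with left action $\psi:N\to qM_n(M_1)q$. The endomorphism algebra of the $N$-$S$-bimodule $H\ot_{M_1}L^2(S)$ is $\psi(N)'\cap qM_n(S)q$. It contains $qM_2$. An element of this algebra that commutes with $qM_2$ lies in $\psi(N)'\cap qM_n(M_1)q=\C q$. Hence $H\ot_{M_1}L^2(S)$ is factorial, and it becomes irreducible when we add the left action of $M_2$.

The $N$-$S$-bimodule $L^2(S)$ is also factorial. So the infinite multiples are isomorphic if and only if there is a non-zero intertwiner. Such an intertwiner is a non-zero row $v\in M_{1,n}(S)q$ with $av=v\psi(a)$ for $a\in N$. An embedding of $H$ in $L^2(S)$ gives such a row with entries in $L^2(S)$, and we take its polar part. Conversely, $v$ gives a non-zero bimodule map from $H$ to $L^2(S)$.

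(2) By the first paragraph, both bimodules are irreducible. The embedding of $U\ot U'$ in $L^2(S)$ gives, as above, a non-zero intertwiner
$$U'\ot_{M_2}\big(U\ot_{M_1}L^2(S)\big)\longrightarrow L^2(S).$$
We conclude by Frobenius reciprocity for $U'$.
\end{proof}

\subsection{Operator-valued circular systems}\label{sec:circular}

For a tracial von Neumann algebra $B$ and a $B$-bimodule $K$, let $\Phi(B,K)$ be Shlyakhtenko's algebra generated by $B$ and the $B$-valued circular system of $K$ \cite{Sh}, see also \cite{KV}. It is the $B$-valued semicircular algebra of $K\oplus\overline K$ with the flip involution, and it depends only on the isomorphism class of $K$. We need two standard identities. If $A=\Phi(B,K)$, then
\begin{equation}\label{eq:iterate}
\Phi(B,K\oplus L)\cong\Phi\big(A,\ L^2(A)\ot_BL\ot_BL^2(A)\big).
\end{equation}
If $N\subset B$ is a von Neumann subalgebra, then
\begin{equation}\label{eq:amalgam}
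\Phi\big(B,(L^2(B)\ot_NL^2(B))^\infty\big)\cong B*_N(N\oot L\F_\infty).
\end{equation}
Both isomorphisms are the identity on $B$.

\section{The symmetric enveloping algebra determines the Morita class}\label{sec:rigid}

Fix $\Pl$ and a color set $I\subset\N$, and put $S=S_I(\Pl)$. Let $I'=\{i',\ i\in I\}$ be a disjoint copy of $I$. We call its elements \emph{new colors}, and we put $\widetilde S=S_{I\sqcup I'}(\Pl)\supset S$.

Let $\mH\subset L^2(\widetilde S)$ be the closed span of the diagrams that have a new color on top and also a new color on the bottom. Let $\Pi$ be the orthogonal projection onto $\mH$. Multiplication by $S$ does not change the number of strings with a new color on either side. Hence $\Pi$ is $S$-bimodular.

\begin{lemma}\label{lem:coarse}
The $S$-bimodule $\mH$ is contained in a multiple of the coarse bimodule.
\end{lemma}

\begin{proof}
Cut the boundary of a diagram in $\mH$ at two points: immediately to the left of the first new color on top, and immediately to the left of the first new color on the bottom. The two resulting arcs spell 1-morphisms $Y_l$ and $Y_r$ between the shadings at the cut points. The box is then an element of
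$$\Hom(Y_r,Y_l)=\bigoplus_U\Hom(U,Y_l)\ot\Hom(Y_r,U),$$
where the sum is orthogonal and runs over irreducible 1-morphisms. Once the shadings at the cut points are fixed, the lengths and colors of the two arcs vary independently. Summing over them gives
$$\mH=\bigoplus_U\mH^l_U\ot\mH^r_U,$$
where $U$ runs over the irreducible 1-morphisms of all four shading types.

A string of an element of $S$ cannot be joined to a string with a new color. So left multiplication attaches a tangle to the left arc only. For the same reason, right multiplication attaches a tangle to the right arc only. Thus the left action has the form $\pi_U(x)\ot1$ on $\mH^l_U\ot\mH^r_U$, and the right action has the form $1\ot\rho_U(y)$. The representations $\pi_U$ and $\rho_U$ are normal because the actions on $L^2(\widetilde S)$ are normal.
\end{proof}

An orthogonal transformation of the real Hilbert space spanned by the colors preserves the rule for joining strings. Applied to every string, it gives a trace preserving automorphism of $\widetilde S$. For $0<t<\pi/2$ and $\ell\in\N$, let $\alpha_{t,\ell}$ be the automorphism that rotates the plane spanned by $i$ and $i'$ through the angle $t$ if $i\leqslant\ell$, and through $\pi/2$ otherwise. Then $\|\alpha_{t,\ell}(x)-x\|_2\to0$ for every $x\in S$, as $t\to0$ and $\ell\to\infty$.

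For a word $w$ in $I$, put $c(w)=\cos(t)^{2|w|}$ if all its colors are at most $\ell$, and $c(w)=0$ otherwise. Let $x_{w,w'}$ be the component of $x\in S$ with top word $w$ and bottom word $w'$. The images of distinct components involve disjoint sets of colorings. Therefore,
\begin{equation}\label{eq:norm}
\|\Pi\alpha_{t,\ell}(x)\|_2^2=\sum_{w,w'}(1-c(w))(1-c(w'))\,\|x_{w,w'}\|_2^2.
\end{equation}
Note that $E_S\circ\alpha_{t,\ell}$ multiplies $x_{w,w'}$ by $(c(w)c(w'))^{1/2}$. It is thus compact on $L^2(S)$, and $S$ has the Haagerup property.

\begin{prop}\label{prop:commuting}
Let $A,B\subset pSp$ be commuting subfactors, with $B$ non-amenable. Then $A\prec M$ or $A\prec M^\op$.
\end{prop}

\begin{proof}
Since $B$ is a non-amenable factor, multiples of the coarse $B$-bimodule have no almost central vectors \cite{Co}. By Lemma \ref{lem:coarse}, there are a finite set $F\subset B$ and a constant $\kappa$ such that
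$$\|\xi\|_2\leqslant\kappa\sum_{y\in F}\|y\xi-\xi y\|_2\quad\text{for all }\xi\in p\mH p.$$
Let $\alpha=\alpha_{t,\ell}$, let $u$ be a unitary of $A$, and put $\xi=p\,\Pi\alpha(u)\,p$. For $y\in F$, the element $\alpha(u)$ commutes with $\alpha(y)$. Hence $\|y\xi-\xi y\|_2\leqslant2\|y-\alpha(y)\|_2$. We also have $\|\Pi\alpha(u)-\xi\|_2\leqslant2\|p-\alpha(p)\|_2$. So we can fix $t$ and $\ell$ such that
\begin{equation}\label{eq:uniform}
\|\Pi\alpha(u)\|_2\leqslant\tfrac12\|p\|_2\quad\text{for every unitary }u\in A.
\end{equation}

Suppose that $A\not\prec M$ and $A\not\prec M^\op$, and take unitaries $u_j\in A$ as in (I1). By (\ref{eq:decomp}), the diagrams with a fixed top word span a right $M^\op$-module of finite dimension. The projection of $u_j$ on this module tends to $0$. Since $c$ vanishes at infinity on the set of words, we get
$$\sum_{w,w'}c(w)\|(u_j)_{w,w'}\|_2^2\longrightarrow0.$$
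Using $M$ in place of $M^\op$ gives the same statement with $c(w')$. By (\ref{eq:norm}), $\|\Pi\alpha(u_j)\|_2\to\|p\|_2$. This contradicts (\ref{eq:uniform}).
\end{proof}

\begin{theo}\label{theo:unique}
Let $(N_1,N_2)$ be a symmetric pair of non-amenable factors in an amplification of $S_I(\Pl)$. Then the category of $N_1$ is Morita equivalent to $\Cl_\Pl$ or to $\overline\Cl_\Pl$.
\end{theo}

\begin{proof}
After cutting by a projection of $N_1$, we may assume that the amplification is $pSp$ with $p\in M$. For the rest of the proof we denote this factor by $S$, and its symmetric pair $(pMp,M^\op p)$ by $(M_1,M_2)$.

Let $A$ and $B$ be any two of the four factors $M_i,N_j$. The closed span of the right-finite $A$-$B$-subbimodules of $L^2(S)$ is stable under left multiplication by elements that quasi-normalize $A$. It is also stable under right multiplication by elements that quasi-normalize $B$. By quasi-regularity it is an $S$-subbimodule. Hence, if $A\prec B$, this span is all of $L^2(S)$.

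By Proposition \ref{prop:commuting}, and after exchanging $M_1$ and $M_2$ if necessary, $N_1\prec M_1$. Then $M_2\prec N_2$ by (I2). If we had $N_2\prec M_1$, then (I3) would give $M_2\prec M_1$, which is false. So Proposition \ref{prop:commuting} gives $N_2\prec M_2$, and therefore $M_1\prec N_1$.

It follows that the $N_1$-$M_1$-bimodule $L^2(S)$ is spanned by subbimodules of finite right dimension, and also by subbimodules of finite left dimension. Choose one of each kind so that they are not orthogonal. The polar part of the projection from one to the other shows that they have isomorphic non-zero subbimodules. Thus $L^2(S)$ contains a non-zero finite index $N_1$-$M_1$-bimodule.

For $A,B\in\{N_1,M_1\}$, let $\Dl(A,B)$ be the category of finite index $A$-$B$-bimodules whose irreducible summands all embed in $L^2(S)$. The involution of $S$ shows that this family is closed under conjugation. By Lemma \ref{lem:induction} and the factoriality of $L^2(S)$ as an $A$-$S$-bimodule, a finite index bimodule $H$ belongs to $\Dl(A,B)$ if and only if $H\ot_BL^2(S)$ embeds in $L^2(S)^\infty$ as an $A$-$S$-bimodule. This condition is stable under relative tensor products. Hence $\Dl$ is a rigid C$^*$-2-category, and we have just shown that it is connected. Its diagonal corners are the categories of $N_1$ and $M_1$, and the latter is $\Cl_\Pl$ or $\overline\Cl_\Pl$.
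\end{proof}

Theorem \ref{theo:rigid} and the direct implication of Theorem \ref{theo:complete} are special cases of Theorem \ref{theo:unique}.

\begin{proof}[Proof of Corollary \ref{coro:TLJ}]
The global index $\sum_Ud(U)^2$ is a Morita invariant \cite{Mu}. For $\delta=2\cos\frac\pi n$ it equals $n/(4\sin^2\frac\pi n)$, which is strictly increasing in $n$. For $\delta\geqslant2$ it is infinite.

Assume that $\delta\geqslant2$. Then $\Cl=\Cl_{TLJ(\delta)}$ is the even part of the representation category of $SU_q(2)$, where $q+q^{-1}=-\delta$. The latter category is torsion-free, that is, each of its connected Q-systems has the form $V\ot\overline V$ with $V$ irreducible \cite{AD}. The bimodules over this Q-system in $\Cl$ are the objects $V\ot Y\ot\overline V$ with $Y\in\Cl$. So any category that is Morita equivalent to $\Cl$ is equivalent to $\Cl$. Finally, the smallest dimension of a non-trivial irreducible object of $\Cl$, or of $\overline\Cl$, is $\delta^2-1$.
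\end{proof}

\section{Morita equivalent planar algebras give stably isomorphic factors}\label{sec:converse}

In this section $I$ is infinite. We first compare two planar algebras $\Pl$ and $\Ql$ with the same even part $\Cl$. We denote their generators by $X_\Pl,X_\Ql\in\Cl$.

Consider diagrams whose top strings come from $\Ql$ and whose bottom strings come from $\Pl$. They span the spaces
$$\Hom(X_\Pl^{\ot m},X_\Ql^{\ot n})\ot\C[I^{2n}\times I^{2m}].$$
The product never joins a top string to a bottom string, so the formulas of Section \ref{sec:prelim} define a $*$-algebra with a trace. The diagrams with no top strings generate the subfactor $B=M^\op$ of $S_\infty(\Pl)$.

The object $X_\Ql=Z_\Ql\ot\overline{Z_\Ql}$ is a Q-system in $\Cl$. Realize it over $B$ and perform a downward basic construction. We obtain an extremal subfactor $N\subset B$ of index $\delta_\Ql^2$ such that
$$K_\Ql:=\overline{H_{X_\Ql}}\cong L^2(B)\ot_NL^2(B).$$
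Under this identification the two caps of $\Ql$ are the maps $b\mapsto\delta_\Ql^{1/2}E_N(b)$ and $b\ot b'\mapsto\delta_\Ql^{-1/2}bb'$.

\begin{lemma}\label{lem:fock}
The mixed algebra has a tracial von Neumann completion $S_\infty(\Ql,\Pl)$. It is isomorphic to $\Phi(B,K_\Ql^\infty)$ by an isomorphism which is the identity on $B$.
\end{lemma}

\begin{proof}
Let $F$ be generated by two complementary projections $q_+,q_-$ with $\tau(q_+)=\delta_\Ql\tau(q_-)$, and by a semicircular family $(s_i)_{i\in I}$ free from them. Then $q_+Fq_+\cong L\F_\infty$ \cite{Dy,Ra}. Consider
$$\mathcal A=(Bq_+\oplus Nq_-)*_{N\ot\C^2}(N\oot F).$$
Its corner $q_+\mathcal Aq_+$ is $B*_N(N\oot q_+Fq_+)$, which is $\Phi(B,K_\Ql^\infty)$ by (\ref{eq:amalgam}).

The elements $c_i=q_+s_iq_-$ form a circular system over $B\oplus N$. After multiplying them by a common scalar, their covariances are
$$E(c_i^*bc_j)=\delta_{ij}\,\delta_\Ql^{1/2}E_N(b),\qquad E(c_ixc_j^*)=\delta_{ij}\,\delta_\Ql^{-1/2}x,$$
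for $b\in B$ and $x\in N$. The Wick words with leading terms
$$b_0\,c_{i_1}c_{i_2}^*\,b_1\cdots c_{i_{2n-1}}c_{i_{2n}}^*\,b_n$$
identify $L^2(q_+\mathcal Aq_+)$ with $\bigoplus_nK_\Ql^{\ot_Bn}\ot\ell^2(I^{2n})$. The product of two Wick words is the sum over $a\geqslant0$ of their concatenation, with the $a$ innermost pairs of letters contracted by the covariances.

The mixed diagrams with $2n$ top strings span $\overline{H_{X_\Ql^{\ot n}}}\ot\ell^2(I^{2n})$, which is the same Hilbert space. In the product of two diagrams, the sum over the bottom contractions is the tensor structure of $U\mapsto\overline{H_U}$. It therefore corresponds to concatenation. The top contractions are the caps of $\Ql$, which are the covariances above. Reflection of a diagram corresponds to the adjoint of a Wick word. Since diagrams are bounded vectors, we get a trace preserving $*$-homomorphism from the mixed algebra to $q_+\mathcal Aq_+$ with $L^2$-dense range.
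\end{proof}

The decomposition (\ref{eq:decomp}) holds for $S_\infty(\Ql,\Pl)$, with the bimodules of $\Ql$ on top and those of $\Pl$ on the bottom. So this algebra is a factor, and its top and bottom subalgebras form a symmetric pair.

\begin{prop}\label{prop:same}
If $\Cl_\Pl$ and $\Cl_\Ql$ are equivalent, then $S_\infty(\Pl)\cong S_\infty(\Ql)$.
\end{prop}

\begin{proof}
Let $K$ be either $K_\Pl$ or $K_\Ql$, and put $A=\Phi(B,K^\infty)$. By Lemma \ref{lem:fock}, $B$ belongs to a symmetric pair in $A$, and its category consists of the bimodules $\overline{H_U}$. Let $L$ be any non-zero object of this category. Lemma \ref{lem:induction} gives $L^\infty\ot_BL^2(A)\cong L^2(A)^\infty$ as $B$-$A$-bimodules. Hence the $A$-bimodule
$$L^2(A)\ot_BL^\infty\ot_BL^2(A)\cong(L^2(A)\ot_BL^2(A))^\infty$$
does not depend on $L$. By (\ref{eq:iterate}),
$$\Phi(B,K^\infty\oplus L^\infty)\cong\Phi(B,K^\infty\oplus K^\infty)\cong A.$$
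Applying this to both choices of $K$, we obtain
$$S_\infty(\Pl)\cong\Phi(B,K_\Pl^\infty\oplus K_\Ql^\infty)\cong S_\infty(\Ql,\Pl).$$
In the same way $S_\infty(\Ql)\cong S_\infty(\Pl,\Ql)$. The top-bottom reflection is a conjugate linear $*$-isomorphism from $S_\infty(\Pl,\Ql)$ to $S_\infty(\Ql,\Pl)$, and also from $S_\infty(\Ql)$ to itself. Therefore $S_\infty(\Ql)\cong S_\infty(\Ql,\Pl)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:complete}]
It remains to prove the converse implication. The top-bottom reflection shows that $S_\infty(\Pl)\cong S_\infty(\overline\Pl)$. So we may assume that $\Cl_\Pl$ and $\Cl_\Ql$ are the corners of a connected 2-category. Take a non-zero 1-morphism $Y$ between its two objects, and let $\Rl$ be the planar algebra generated by $X_\Pl\ot Y$. The even part of $\Rl$ is $\Cl_\Pl$. The planar algebra $\Rl'$ obtained by reversing the shading has even part $\Cl_\Ql$. By Proposition \ref{prop:same}, it is enough to show that $S_\infty(\Rl)$ and $S_\infty(\Rl')$ are stably isomorphic.

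Consider the colored diagrams of $\Rl$ with arbitrary shadings on the left and on the right. They form a $*$-algebra with a positive trace under the same formulas, where a product is zero if the shadings do not match. The two empty diagrams are complementary projections $e_+$ and $e_-$. The corresponding corners are the dense subalgebras of $S_\infty(\Rl)$ and $S_\infty(\Rl')$. For each diagram $x$, the element $x^*x$ lies in one of these corners, so its moments grow at most exponentially. Since the state is tracial, $x$ acts boundedly in the GNS representation.

The completion has corners $S_\infty(\Rl)$ and $S_\infty(\Rl')$, which are factors. A single vertical string is a non-zero element between $e_+$ and $e_-$. Hence the completion is a factor, and its two corners are stably isomorphic.
\end{proof}

\section{Embeddings in $L\F_2\oot L\F_2$ correspond to graphs}\label{sec:embed}

Let $\Lambda$ be a connected locally finite bipartite graph, and let $\mu$ be a positive function on its vertices with $\Lambda\mu=\delta\mu$. For an oriented edge $e$ we write $s(e)$, $t(e)$ and $\bar e$ for its source, its target and its reverse.

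We use the following form of an embedding of $\Pl$ in the graph planar algebra of $(\Lambda,\mu)$ \cite{Jo00,CHPS}. Each morphism $x$ of $\Pl$ acts by a matrix $(x_{\gamma,\gamma'})$, indexed by pairs of paths with the same source and the same target. Composition and adjoints are those of matrices, and tensor product is concatenation of paths. The cap sends the path $e\bar e$ to $(\mu(t(e))/\mu(s(e)))^{1/2}$ times the empty path, and kills all other paths of length two.

We also use two results on free group factors. If $A\subset L\F_2\oot L\F_2$ has a non-amenable relative commutant, then $A\prec L\F_2\ot1$ or $A\prec1\ot L\F_2$, see \cite{OP} and \cite[Theorem 15.1.5]{BO}. In any amplification of $L\F_2$, a non-amenable subfactor has an atomic relative commutant. This is Ozawa's solidity theorem \cite{Oz}.

\begin{prop}\label{prop:graph}
If $S(\Pl)$ embeds unitally in $L\F_2\oot L\F_2$, then $\Pl$ embeds in the planar algebra of some $(\Lambda,\mu)$ with $\sum_v\mu(v)^2<\infty$.
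\end{prop}

\begin{proof}
Write $S=S(\Pl)\subset F_1\oot F_2$ with $F_i=L\F_2$. Since $M^\op$ is non-amenable, we may assume that $M\prec F_1$. Let $\mathcal K$ be the closed span of the right-finite $M$-$F_1$-subbimodules of $L^2(F_1\oot F_2)$. It is non-zero and stable under the right action of $F_2$. It is stable under the left action of $S$ because $M$ is quasi-regular in $S$. So $\mathcal K$ is an $S$-$(F_1\oot F_2)$-bimodule of right dimension at most $1$.

By solidity, every right-finite $M$-$F_1$-bimodule is a direct sum of irreducible ones. Let $(H_v)_v$ be representatives of the irreducible ones. The left action of $M^\op$ and the right action of $F_2$ commute with the actions of $M$ and $F_1$. Hence
$$\mathcal K=\bigoplus_vH_v\ot K_v,$$
where each $K_v$ is an $M^\op$-$F_2$-bimodule, possibly zero. If $a_v$ and $b_v$ are the right dimensions of $H_v$ and $K_v$, then
\begin{equation}\label{eq:finite}
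0<\sum_va_vb_v\leqslant1.
\end{equation}

Realize the string $Z$ as a bimodule between $M$ and a second II$_1$ factor. We amplify the second factor so that both dimensions of $Z$ are $\delta$. Fix $v_0$ with $b_{v_0}>0$. The vertices of $\Lambda$ are the irreducible bimodules obtained from $H_{v_0}$ by tensoring alternately with $\overline Z$ and $Z$ on the left. The edges from an even vertex $v$ to an odd vertex $w$ are the elements of an orthonormal basis of $\Hom(H_v,Z\ot H_w)$. Their reverses are given by Frobenius reciprocity, normalized to be isometries. Let $\mu$ be the right dimension, so that $\mu(v)=a_v$ on even vertices. Then $\Lambda\mu=\delta\mu$. In particular, adjacent weights have ratio at most $\delta$, and all valences are at most $\delta^2$.

The morphisms of $\Pl$ act on the spaces $\Hom(H_v,Z\ot\overline Z\ot\cdots\ot H_w)$, which have paths as orthonormal bases. As $Z$ is extremal, its partial trace preserves the traces given by right dimension. So the partial trace of the projection of $Z\ot H_w$ onto a copy of $H_v$ is $\mu(v)/\mu(w)$, and likewise for $\overline Z$. This gives the required formula for the cap, and $\Pl$ embeds in the planar algebra of $(\Lambda,\mu)$.

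It remains to show that $\mu$ is square summable. Let $\Gamma$ be the restriction of $\Lambda^2$ to the even vertices. It is symmetric, $H_X\ot_MH_v\cong\bigoplus_w\Gamma_{wv}H_w$, and $\Gamma a=\delta^2a$. Since $X$ is self-dual and $\mathcal K$ is a left $S$-module, Lemma \ref{lem:induction}(2) gives
$$H_X\ot_M\mathcal K\cong\overline{H_X}\ot_{M^\op}\mathcal K.$$
Comparing the multiplicity spaces of $H_w$ on both sides, we find
$$\bigoplus_v\Gamma_{wv}K_v\cong\overline{H_X}\ot_{M^\op}K_w.$$
Hence $\Gamma b=\delta^2b$.

Consider the irreducible Markov chain with transition probabilities $\Gamma_{vw}a_w/(\delta^2a_v)$. Both $(a_vb_v)_v$ and $(a_v^2)_v$ are non-zero stationary measures. The first is finite by (\ref{eq:finite}). So the chain is positive recurrent, and its stationary measure is unique up to a scalar. Thus $\sum_va_v^2<\infty$. The odd part of $\mu$ is $\delta^{-1}\Lambda a$, which has the same $\ell^2$-norm.
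\end{proof}

For the converse we use the semifinite algebra of a graph from \cite{GJS11}.

\begin{prop}\label{prop:embed}
If $\Pl$ embeds in the planar algebra of $(\Lambda,\mu)$ and $\sum_v\mu(v)^2<\infty$, then $S(\Pl)$ embeds unitally in $L\F_2\oot L\F_2$.
\end{prop}

\begin{proof}
Let $\mathcal F=L\F_\infty\oot B(\ell^2\N)$. Inside $L\F_\infty$, choose a diffuse abelian algebra $D$ and a circular family free from $D$. Choose orthogonal projections $p_v\in D\oot\ell^\infty(\N)$, each with finite support in $\N$, such that $\Tr(p_v)=\mu(v)$. For each unoriented edge take a matrix of distinct elements of the circular family, using disjoint sets of elements for different edges. Compress it by the projections at the two ends of the edge and rescale. This gives a circular system $c_e=c_{\bar e}^*\in p_{s(e)}\mathcal Fp_{t(e)}$ over the algebra generated by the $p_v$, with covariance
$$E(c_ec_f)=\delta_{f,\bar e}\Big(\frac{\mu(t(e))}{\mu(s(e))}\Big)^{1/2}p_{s(e)}.$$
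For a path $\gamma=e_1\cdots e_n$, let $W(\gamma)$ be the Wick word with leading term $c_{e_1}\cdots c_{e_n}$. For the empty path at $v$ put $W(\gamma)=p_v$.

Let $\overline{\mathcal F}$ be the conjugate algebra, and put $p=\sum_{v\text{ even}}p_v\ot\overline{p_v}$. This projection has finite trace because $\mu$ is square summable. For $x\in D(n,m)$ define
$$\Theta(x)=\sum_{\gamma,\gamma'}x_{\gamma,\gamma'}\,W(\gamma)\ot\overline{W(\gamma')}\ \in\ p(\mathcal F\oot\overline{\mathcal F})p.$$
The valences and the ratios of adjacent weights are bounded. So the blocks of this sum between the projections $p_v\ot\overline{p_v}$ are uniformly bounded, and each row and column has a bounded number of non-zero blocks. Hence $\Theta(x)$ is a bounded operator.

The covariance above is the cap of the graph planar algebra. The product formula for Wick words therefore gives the top contractions in the first tensor factor and the bottom contractions in the second. So $\Theta$ is multiplicative. The reflection of $x$ has entry $\overline{x_{\gamma,\gamma'}}$ at the pair of reversed paths, since the weights from bending $\gamma$ and $\gamma'$ cancel. So $\Theta$ preserves the involution. A Wick word of positive length has trace zero, so $\Theta$ preserves the normalized traces.

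Thus $S(\Pl)$ embeds in a finite amplification of $L\F_\infty\oot L\F_\infty$. This amplification is isomorphic to $L\F_\infty\oot L\F_\infty$ \cite{Ra}, which is contained in $L\F_2\oot L\F_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:embed}]
The first statement follows from Propositions \ref{prop:graph} and \ref{prop:embed}. Every graph planar algebra with loop parameter $\delta$ contains $TLJ(\delta)$, which gives the second. Finally, a positive square summable eigenvector has eigenvalue $\|\Lambda\|$. No finite graph has norm in $(2,\|E_{10}\|)$ \cite[Appendix I]{GHJ}. The same is true for infinite graphs, since the norm of a graph is the supremum of the norms of its finite subgraphs.
\end{proof}

\end{document}
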